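# Boxing inequalities and linear extension of $W^{1,1}$-traces from arbitrary closed sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closed sets $S\subset\mathbb R^n$, $n\ge2$, for which the trace space $W^{1,1}(\mathbb R^n)|_S$ has a bounded linear extension operator. Two conditions are together necessary and sufficient. The first forbids pieces of $S$ of positive finite area that can be cut out by a set of finite perimeter; this is the general form of Peetre's obstruction for the hyperplane. The second is a packing condition on a rectifiable part of $\partial S$, equivalent to a Poincaré–Wirtinger trace inequality. In particular, the von Koch curve admits a linear extension operator and the Sierpiński carpet does not. For every $d\in[n-1,n]$, some Ahlfors $d$-regular set admits none.

## 1. Introduction

Let $n\ge2$ and let $\mathcal H$ denote the $(n-1)$-dimensional Hausdorff measure. For $u\in W^{1,1}(\mathbb R^n)$, $\mathcal H$-almost every point is a Lebesgue point. Hence the precise representative $u^*$ has a trace $u|_S$ on every closed set $S$, defined up to $\mathcal H$-null sets. The traces form a Banach space $W^{1,1}|_S$ under the quotient norm. A *linear extension operator* for $S$ is a bounded linear map
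$$\operatorname{Ext}:W^{1,1}|_S\to W^{1,1}(\mathbb R^n)\quad\text{with}\quad(\operatorname{Ext}f)|_S=f.$$

For $W^{1,p}$ with $p>1$, such operators were constructed by Jonsson–Wallin [JW] on Ahlfors $d$-regular sets with $n-p<d<n$, by Shvartsman [S1] for $d=n$, and by Vodop'yanov–Tyulenev [VT] on $d$-thick sets. For $p>n$ they exist on every closed set, by Shvartsman [S2] and Fefferman–Israel–Luli [FIL]. See [T1] for the history of the problem.

For $p=1$ the answer depends on the set. A half-space has a linear extension operator, given by reflection. On a hyperplane the trace space is $L^1$ by Gagliardo [Ga], and Peetre [Pe] showed that no linear extension operator exists; see also Pełczyński–Wojciechowski [PW].

Recently, Tyulenev [T2] described weighted $W^{1,1}$-traces on Ahlfors regular sets through a nonlinear extension and asked when it can be made linear. Chikalov [Ch] proved a theorem of Peetre type for limiting Besov spaces. García-Bravo–Rajala [GR2] asked, for planar domains, whether linearity survives the passage from $BV$-extension to $W^{1,1}$-extension. These works concern special classes of sets, which leaves the following.

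**Question.** Which closed sets admit a linear extension operator for $W^{1,1}$?

We answer this for all closed sets. To our knowledge, neither a characterization nor the second obstruction below was known. We do not treat weights, and our operator is obtained by compactness rather than by a formula.

### 1.1. The exposed boundary

Sets of finite perimeter are assumed to have finite volume. For such a set $E$, let $E^{(1)}$ be its set of density points and $\partial^*E$ its reduced boundary. We call $E$ *exterior* to $S$ if $\mathcal H(S\cap E^{(1)})=0$.

The *exposed boundary* $\Gamma$ of $S$ is the essential union of the sets $S\cap\partial^*E$ over all exterior sets $E$. That is, $\Gamma$ is a countable union of such sets which contains every other one up to an $\mathcal H$-null set. It exists by Lemma 2.3. It is a countably rectifiable subset of $\partial S$, often of locally infinite measure.

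### 1.2. Characterization of linear extension

**Theorem 1.1.** *A closed set $S\subset\mathbb R^n$ admits a linear extension operator if and only if both of the following hold.*

**(A)** *No set $E$ of finite perimeter satisfies $0<\mathcal H(S\cap E^{(1)})<\infty$.*

**(B)** *There are a Borel function $r:\Gamma\to(0,1]$ and $\kappa<\infty$ such that, for all $u\in C_c^\infty(\mathbb R^n)$,*
$$\int_\Gamma\frac1{|B(x,r(x))|}\int_{B(x,r(x))}|u(x)-u(y)|\,dy\,d\mathcal H(x)\le\kappa\int_{\mathbb R^n}|\nabla u|.\tag{1.1}$$

*In this case $1+\inf\|\operatorname{Ext}\|$ and $1+\inf\kappa$ are comparable, with constants depending only on $n$.*

Condition (B) has a geometric formulation. Let $\Lambda=\Lambda(n)$ be the large constant fixed in Lemma 4.1. A closed set $E$ is *$\ell$-regular* if, for all $y\in\partial E$ and $0<t\le\ell$,
$$\mathcal H(\partial E\cap B(y,t))\le\Lambda t^{n-1},\qquad\min\{|B(y,t)\cap E|,|B(y,t)\setminus E|\}\ge t^n/\Lambda.$$
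Half-spaces and cubes of side $\ell$ are examples.

**Theorem 1.2.** *Condition (B) holds if and only if there are a Borel function $\rho:\Gamma\to(0,1]$ and $\kappa'<\infty$ such that*
$$\mathcal H\big(\{x\in\Gamma\cap B(y,\ell):\operatorname{dist}(x,\partial E)\le\rho(x)\}\big)\le\kappa'\ell^{n-1}\tag{1.2}$$
*for all $y\in\mathbb R^n$, all $\ell>0$ and all $\ell$-regular sets $E$. The best constants $\kappa$ and $\kappa'$ are comparable.*

Thus the sheets of $\Gamma$ must have collars, as thin as we like, such that no regular surface runs inside too many of them.

### 1.3. Applications

Write $\mathcal H^d_\infty$ for Hausdorff content. A set $S$ is *$d$-thick* if $\mathcal H^d_\infty(S\cap B(x,t))\ge ct^d$ for $x\in S$ and $0<t\le1$.

**Corollary 1.3.** *Suppose that $\Gamma$ has locally finite $\mathcal H$-measure; for instance, $\partial S$ has locally finite measure or is purely $(n-1)$-unrectifiable. Then $S$ admits a linear extension operator if and only if (A) holds, and its norm can be taken at most $C(n)$. Moreover, every $d$-thick closed set with $d>n-1$ satisfies (A).*

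**Corollary 1.4.** *Let $K\subset\mathbb R$ be closed. Then $\mathbb R^{n-1}\times K$ admits a linear extension operator if and only if $K$ has no isolated points and the endpoints of the components of $\mathbb R\setminus K$ form a finite union of discrete sets.*

**Corollary 1.5.** *The Sierpiński carpet admits no linear extension operator. For each $d\in[n-1,n]$, some compact Ahlfors $d$-regular set admits none.*

Corollary 1.3 covers the von Koch curve. Corollary 1.5 shows that the linear extension theorems of [JW, S1] fail at $p=1$, even under the measure density condition.

### 1.4. The method

Our starting point is the argument by which Huang–Lahti–Li–Wang [HLLW] prove boxing inequalities on John domains, which goes back to Gustin [Gu]. One stops a family of balls when a set reaches an intermediate density, pays for each ball by a relative isoperimetric inequality, and integrates over levels. We iterate this argument to get a boxing inequality for maps into metric spaces. It yields a linear extension with values in $BV$. Condition (A) confines the error to a jump on $\Gamma$, and condition (B) lets us remove the jump linearly.

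Several ingredients have predecessors.

- Repeated removal of a smallest piece that saves perimeter follows Young [Y], and the density estimates are those of David–Semmes [DS]. A related atomic decomposition of $BV$ is in [SSS].
- Extension by partitions adapted to a distance function is due to Lee–Naor [LN].
- Minimax arguments producing linear operators appear in Moitra [Mo] and Makarychev–Makarychev [MM].
- The role of boundary jumps in $W^{1,1}$-extension was identified for domains in [GR1].

**Structure.** Section 2 contains preliminaries. Section 3 proves the boxing inequality for metric-valued maps, and Section 4 proves Theorem 1.2. Sufficiency and necessity in Theorem 1.1 are proved in Sections 5 and 6. Section 7 derives the corollaries.

## 2. Preliminaries

Constants $C,c$ depend only on $n$. We write $W=W^{1,1}(\mathbb R^n)$ and $BV=BV(\mathbb R^n)$, both with the norm $\|u\|=\|u\|_1+|Du|(\mathbb R^n)$. Put
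$$J=\{u\in W:u|_S=0\},\qquad\operatorname{osc}(u,B)=\frac1{|B|}\int_B|u-u_B|,$$
where $u_B$ is the mean of $u$ over $B$.

### 2.1. Functions of bounded variation

We use the standard theory in [AFP], including the coarea formula and the relative isoperimetric inequality. Up to $\mathcal H$-null sets, a set $E$ of finite perimeter has density $1/2$ on $\partial^*E$ and density $0$ or $1$ elsewhere. Also $P(E,B(x,t))=o(t^{n-1})$ for $\mathcal H$-a.e. $x\notin\partial^*E$.

Closed balls of $BV$ are compact in $L^1_{\rm loc}$. By cutting off and averaging, each $u\in BV$ is an $L^1$-limit of compactly supported step functions $u_k$ on fine cubic lattices, with $|Du_k|(\mathbb R^n)\le C|Du|(\mathbb R^n)$.

Let $\Sigma$ be the graph, in a direction $e$, of a $C^1$ function with Lipschitz constant at most $1/10$. Let $h$ be the signed height above $\Sigma$. Each $u\in BV$ has traces $u^\pm\in L^1(\Sigma)$ from $\{\pm h>0\}$, depending continuously on $u$. They are Lebesgue limits over half-balls, and $L^1$-limits of averages over short segments parallel to $e$. On $\Sigma$ we have $|Du|=|u^+-u^-|\mathcal H$. The trace Poincaré inequality gives
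$$\sum_\pm\int_\Sigma\frac1{|B(x,r)|}\int_{B(x,r)\cap\{\pm h>0\}}|u^\pm(x)-u(y)|\,dy\,d\mathcal H(x)\le C_2|Du|(\{0<|h|<2r\}).\tag{2.1}$$

For a closed set $F$, take a smooth Whitney partition of unity $\{\varphi_i\}$ of $\mathbb R^n\setminus F$. It is subordinate to balls $B_i$ of bounded overlap, with radii comparable to $d_F=\min\{1,\operatorname{dist}(\cdot,F)\}$. Define
$$\mathcal S_Fv=v-\sum_i\varphi_i\,(v-v_{B_i}).\tag{2.2}$$
By Poincaré's inequality the series converges absolutely in $BV$, and
$$\|\mathcal S_Fv\|+\int_{\mathbb R^n\setminus F}\frac{|v-\mathcal S_Fv|}{d_F}\le C\|v\|.\tag{2.3}$$
The function $\mathcal S_Fv$ is smooth off $F$ and has the same traces as $v$ on $F\cap\Sigma$.

We need two further theorems.

- **Meyers–Ziemer** [MZ]. If $\nu(B(x,t))\le t^{n-1}$ for all balls, then $\int|u^*|\,d\nu\le C\|\nabla u\|_1$ for $u\in W$.
- **Grothendieck and Dunford–Pettis** [AK, Chapter 5]. Every bounded linear operator from a space $C(K)$ into an $L^1$-space is weakly compact. So the image of the unit ball is uniformly integrable, and uniformly small outside a set of finite measure.

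### 2.2. The boxing argument

**Lemma 2.1.** *If $F$ has finite perimeter, then the points where its upper density exceeds $1/4$ can be covered by balls $B(x_i,r_i)$ with $\sum r_i^{n-1}\le CP(F)$ and $\sum r_i^n\le C|F|$.*

*Proof.* By continuity, each such point is the center of a ball in which $F$ has density exactly $1/4$. The radii are bounded. Apply the $5$-covering theorem, and use the relative isoperimetric inequality in the disjoint balls. ∎

The *cutoff* of a family of balls $B_i=B(x_i,r_i)$ is $\psi=\min\{1,\sum_i(2-|x-x_i|/r_i)_+\}$. It satisfies $\|\nabla\psi\|_1\le C\sum r_i^{n-1}$ and $\|\psi\|_1\le C\sum r_i^n$. When these sums are finite, $\psi=1$ on $\bigcup B_i$ and $\psi^*=0$ $\mathcal H$-a.e. outside $\bigcup2B_i$.

The next lemma is essentially known [CDLP, La].

**Lemma 2.2.** *Let $E$ have finite perimeter.*

*(a) For $\mathcal H$-a.e. $x\in E^{(1)}$ we have $\mathcal H^{n-1}_\infty(B(x,t)\setminus E^{(1)})=o(t^{n-1})$.*

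*(b) If $E$ is exterior, there are $w_k\in J$ with $w_k\to\chi_E$ in $L^1$ and $\|w_k\|\le C\|\chi_E\|$.*

*Proof.* (a) Let $x\in E^{(1)}$ satisfy $P(E,B(x,t))=o(t^{n-1})$. By averaging, $P(B(x,t')\setminus E)=o(t^{n-1})$ for some $t'\in(t,2t)$. Apply Lemma 2.1 to this set.

(b) Let $v_k\to\chi_E$ be mollifications. Choose $t_k\in(1/4,1/2)$ with $P(\{v_k>t_k\})\le4P(E)$. Then $F_k=\{v_k>t_k\}\setminus E$ has perimeter at most $5P(E)$, and $|F_k|\to0$. Let $\psi_k$ be the cutoff of the balls that Lemma 2.1 gives for $F_k$, and set $w_k=(2v_k-1)_+(1-\psi_k)$. The convergence and the bound follow. Since $w_k=0$ a.e. outside $E$, we have $w_k^*=0$ at all Lebesgue points outside $E^{(1)}$. Thus $w_k\in J$. ∎

### 2.3. Structure of the exposed boundary

Fix a finite $1/100$-dense subset $\mathcal D$ of the unit sphere.

**Lemma 2.3.** *The exposed boundary exists. Up to a null set, it is a countable union of disjoint compact sets $\Gamma_j$ with the following properties.*

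*(a) $\Gamma_j$ lies in a graph $\Sigma_j$ as in Section 2.1, with direction $e_j\in\mathcal D$.*

*(b) $\Gamma_j\subset\partial^*E_j$ for an exterior set $E_j$ with $\chi_{E_j}^+=1$ and $\chi_{E_j}^-=0$ on $\Gamma_j$.*

*(c) For some $\delta_j>0$, the tube $U_j=\{x+te_j:x\in\Gamma_j,\ 0<t<\delta_j\}$ does not meet $S$.*

*Consequently $\sum_j\chi_{U_j}\le\#\mathcal D$.*

*Proof.* For an exterior set $E$ and $e\in\mathcal D$, let $A(E,e)$ be the part of $S\cap\partial^*E$ where the inner normal is within $1/100$ of $e$. By the slicing theorem [AFP, Theorem 3.108], $\mathcal H$-a.e. $x\in A(E,e)$ satisfies $x+te\in E^{(1)}$ for all small $t>0$. Almost every line parallel to $e$ misses $S\cap E^{(1)}$. Hence, up to a null set, $A(E,e)$ is covered by the countably many Borel sets
$$\{x\in S\cap B(0,k):\ (x+(0,1/k]e)\cap S=\emptyset,\ \ i/k\le x\cdot e<(i+1)/k\}.$$
Each of these is bounded and meets each line parallel to $e$ at most once. By the area formula, the $\mathcal H$-measures of its intersections with countable unions of sets $A(E,e)$ have a finite supremum. This supremum is attained, and the union of the maximizers is $\Gamma$.

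Rectifiability and inner regularity now give (a)–(c). Tubes with the same direction are disjoint, because their segments start on $S$ and do not meet $S$ again. ∎

For $u\in BV$ put $[u]=u^+-u^-$ on each $\Gamma_j$. Then $\|[u]\|_{L^1(\Gamma)}=|Du|(\Gamma)$.

**Lemma 2.4.** *Every $f\in L^1(\Gamma)$ equals $[z]$ for some $z=\sum_ic_i\chi_{F_i}$, where the $F_i$ are exterior and $\sum|c_i|\,\|\chi_{F_i}\|\le C\|f\|_{L^1(\Gamma)}$.*

*Proof.* Let $A\subset\Gamma_j$ be compact with $\mathcal H(A)>0$. Cover it by finitely many small open balls with $\sum r_i^{n-1}\le C\mathcal H(A)$, and let $U$ be their union. Then $F=E_j\cap U$ is exterior. Since $\mathcal H(\Gamma\cap E_j^{(1)})=0$, small enough balls give
$$\|\chi_F\|\le C\mathcal H(A),\qquad\|[\chi_F]-\chi_A\|_{L^1(\Gamma)}\le P(E_j,\overline U\setminus A)\le\tfrac14\mathcal H(A).$$
So every $f$ is within $\frac12\|f\|_{L^1(\Gamma)}$ of the jump of a finite sum with the required bound. Iterate on the remainder. ∎

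## 3. Boxing inequality for maps into metric spaces

We work on the nearest-neighbor graph $\mathbb Z^n$. Here $P(F)$ is the number of edges leaving $F$. For $F\subset U$, $P(F,U)$ is the number of edges between $F$ and $U\setminus F$.

If $d'$ is a pseudometric on a lattice cube $R$ of side $k$, then
$$\sum_{x,y\in R}d'(x,y)\le k^{n+1}\sum_{\text{edges }xy\subset R}d'(x,y).\tag{3.1}$$
Indeed, join each pair by changing one coordinate at a time. Each edge is used at most $k^{n+1}$ times.

For a finite set $F$, let $Q_i$ be the maximal dyadic cubes in which $F$ has density greater than $2^{-n-1}$. They cover $F$, and the density in each is at most $1/2$. Applying (3.1) to $|\chi_F(x)-\chi_F(y)|$ gives the discrete boxing inequality
$$\sum_i\ell(Q_i)^{n-1}\le2^{n+1}P(F),\qquad\#Q_i\le2^{n+1}\#F.\tag{3.2}$$

**Theorem 3.1.** *Let $u$ map a finite set $U_0\subset\mathbb Z^n$ into a metric space $(Z,d)$, and put*
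$$\mu(F)=\sum_{x\in F}\ \sum_{y\in U_0,\,y\sim x}d(u(x),u(y)).$$
*For every $s>0$ there is a partition $\{F_i\}$ of $U_0$ with $\operatorname{diam}u(F_i)\le s$ and*
$$\sum_iP(F_i)\le C\big(P(U_0)+s^{-1}\mu(U_0)\big).$$

*Proof.* Rescale $d$ so that $s=6$. For $F\subset U_0$, let $\gamma(F)$ be the minimum of $\sum P(F_i)$ over covers of $F$ by sets $F_i\subset U_0$ with $\operatorname{diam}u(F_i)\le6$. It is monotone and subadditive. Replacing $F_i$ by $F_i\setminus\bigcup_{k<i}F_k$ at most doubles the sum, so it suffices to estimate $\gamma(U_0)$.

Put $m(F)=P(F)+K\mu(F)$, with $K=K(n)\ge1$ chosen below. We show $\gamma(U)\le Cm(U)$ for $U\subset U_0$ by induction on $\#U$. Let $E\subset U$ be a nonempty set of least cardinality with $4P(E,U)\le m(E)$; the set $U$ itself qualifies. Then
$$m(U\setminus E)=m(U)-m(E)+2P(E,U)\le m(U)-\tfrac12m(E).$$
So it is enough to prove $\gamma(E)\le CP(E)$, which we do without the induction hypothesis. By minimality,
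$$m(F)\le4P(F,U)\quad\text{whenever }F\subset U\text{ and }\#F<\#E.\tag{3.3}$$
Call a dyadic cube $Q$ *small* if $\ell(Q)=1$ or $\#(3Q)<\#E$.

**Claim.** *There is $C_1=C_1(n)$ with $\gamma(U\cap Q)\le C_1\ell(Q)^{n-1}$ for all small $Q$.*

We induct on $\ell=\ell(Q)$. Let $L=L(n)$ be a large power of two. If $\ell\le L$, singletons give the claim provided $C_1\ge2nL$.

Let $\ell>L$ and $V=U\cap3Q$. By (3.3),
$$P(V)+K\mu(V)\le4P(3Q)\le C\ell^{n-1}.\tag{3.4}$$
Define a pseudometric $d'$ on $\mathbb Z^n$ as $\min\{1,d(u(x),u(y))\}$ if both points lie in $V$, as $1$ if exactly one does, and as $0$ otherwise. Its sum over all edges is at most $C\ell^{n-1}$.

Divide $3Q$ into $(3L)^n$ cubes $R$ of side $\ell/L$. By (3.1), there are $x_R\in R$ with $\sum_R\sum_{x\in R}d'(x,x_R)\le C\ell^n/L$. Put
$$\mathcal N=\{u(x_R):x_R\in V\},\qquad\varphi=\min\{2,\operatorname{dist}(u,\mathcal N)\}\ \text{ on }V.$$
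Then $\#\{\varphi\ge1\}\le C\ell^n/L$.

For $1\le j\le\ell$, let $Q^j$ be the cube concentric with $Q$ of side $\ell+2j$. For $t\in(1,2)$, consider $F=\{x\in U\cap Q^j:\varphi(x)>t\}$. An edge from $x\in F$ to $y\in U\setminus F$ is of one of two kinds. Either it starts in the outer layer of $Q^j$, or it lies in $V$ and has $\varphi(y)\le t<\varphi(x)$. Averaging over $j$ and $t$, and using (3.3), we find such an $F$ with
$$P(F)\le4P(F,U)\le\frac{8n}\ell\,\#\{\varphi\ge1\}+4\mu(V)\le C\Big(\frac1L+\frac1K\Big)\ell^{n-1}.$$
Fix $K$ and $L$ so large that (3.2) covers $F$ by dyadic cubes with $\sum\ell(Q_i)^{n-1}\le\frac12\ell^{n-1}$. These cubes are smaller than $Q$, so $\gamma(F)\le\frac12C_1\ell^{n-1}$ by induction.

The rest of $U\cap Q$ is covered by the sets $\{x\in V:d(u(x),z)\le t_z\}$, $z\in\mathcal N$, for any choice of $t_z\in(2,3)$. By averaging, we may choose $t_z$ so that each has perimeter at most $P(V)+\mu(V)$. Hence
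$$\gamma(U\cap Q)\le C(3L)^n\ell^{n-1}+\tfrac12C_1\ell^{n-1}.$$
This proves the claim when $C_1$ is large.

Finally, cover $E$ by the cubes in (3.2), and divide each $Q_i$ into dyadic cubes of side $\max\{1,\ell(Q_i)/16\}$. These are small, because $2^{n+1}(3/16)^n<1$. The claim gives $\gamma(E)\le CP(E)$. ∎

**Proposition 3.2.** *Give $\mathbb R^N$ the $\ell^1$-norm, and let $X\subset\mathbb R^N$ be a subspace. For each $u=(u_1,\dots,u_N)\in W^N$ there is an $X$-valued $v\in BV^N$ with*
$$|v-u|\le5\operatorname{dist}(u,X)\ \text{ a.e.},\qquad\sum_i\|v_i\|\le C\sum_i\|u_i\|.$$
*The constant does not depend on $N$ or $X$.*

*Proof.* First let $u:\mathbb Z^n\to\mathbb R^N$ be finitely supported. Put $\mathcal E(u)=\sum_{\text{edges}}|u(x)-u(y)|$ and $\delta=\operatorname{dist}(u,X)$. By the coarea formula, there are $t_k\in(2^k,2^{k+1})$, $k\in\mathbb Z$, with $\sum_k2^kP(\{\delta>t_k\})\le\mathcal E(u)$.

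Apply Theorem 3.1 with $s=2^k$ to each set $\{t_k<\delta\le t_{k+1}\}$. The resulting pieces $F_{k,i}$ satisfy $\sum_{k,i}2^kP(F_{k,i})\le C\mathcal E(u)$. On $F_{k,i}$, let $v$ be a point of $X$ nearest to one fixed point of $u(F_{k,i})$. Then $|v-u|\le5\cdot2^k\le5\delta$ there. On $\{\delta=0\}$ put $v=u$. We obtain
$$\mathcal E(v)\le\mathcal E(u)+5\sum_{k,i}2^kP(F_{k,i})\le C\mathcal E(u).$$
Since also $|v|\le6|u|$, the proposition holds for step functions. Approximate each $u_i$ by step functions on a common lattice, and pass to an a.e. convergent subsequence. ∎

## 4. Functional and geometric forms of condition (B)

The next lemma reduces linear estimates on $BV$ to regular sets. A *cell* is a closed unit cube with vertices in $\mathbb Z^n$.

**Lemma 4.1.** *There is $\Lambda=\Lambda(n)$ with the following property. If $E$ is a finite union of cells, then $\chi_E=\sum_i\pm\chi_{Q_i\cap F_i}$ a.e. Here the sum is finite, $Q_i$ is a cube of side $\ell_i$, $F_i$ is $\ell_i$-regular, and $\sum\ell_i^{n-1}\le CP(E)$.*

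*Proof.* Fix a small $\varepsilon=\varepsilon(n)$. Say that a cube $Q$ made of cells *reduces* $E$ if
$$\min\{P(E\setminus Q),P(E\cup Q)\}\le P(E)-\varepsilon\ell(Q)^{n-1}.$$
We claim that $E$ is $\ell$-regular if no cube of side less than $\ell$ reduces it.

Let $y\in\mathbb Z^n\cap\partial E$, $R_m=y+[-m,m]^n$ and $s_m=|E\cap R_{m+1}\setminus R_m|$. For $2m<\ell$, comparison with $E\setminus R_m$ gives
$$\mathcal H(\partial E\cap R_m)\le s_m+\varepsilon(2m)^{n-1},\qquad P(E\cap R_m)\le2s_m+\varepsilon(2m)^{n-1}.$$
In particular $\mathcal H(\partial E\cap R_m)\le Cm^{n-1}$.

Suppose that $|E\cap R_m|\le\varepsilon m^n$ for a power of two with $2\le m<\ell/2$. Some $m'\in[m/2,m)$ has $s_{m'}\le2\varepsilon m^{n-1}$. The isoperimetric inequality for $E\cap R_{m'}$ then gives
$$|E\cap R_{m/2}|\le C\varepsilon^{n/(n-1)}m^n\le\varepsilon(m/2)^n.$$
Iterating, we get $|E\cap R_1|<1$. This is impossible, since $y$ is a vertex of a cell of $E$. The same argument applies to the complement.

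For bounded radii the regularity bounds are trivial. For larger radii they follow by moving to a nearby lattice point of $\partial E$ and covering. This proves the claim.

A bounded nonempty $E$ is not $\ell$-regular for large $\ell$. So it has a reducing cube $Q$ of least side $\ell$, and both $E$ and the closure of its complement are $\ell$-regular. Use the appropriate one of the identities
$$\chi_E=\chi_{E\setminus Q}+\chi_{Q\cap E},\qquad\chi_E=\chi_{E\cup Q}-\chi_{Q\setminus E},$$
and repeat with the new set. Each step lowers the perimeter by at least $\varepsilon\ell^{n-1}\ge\varepsilon$. ∎

Section 6 will produce an averaged version of (1.1), so we start from that.

**Proposition 4.2.** *Let $\sigma$ be a measure on $\Gamma\times(0,1]$ with first marginal $\mathcal H|_\Gamma$. Let $\rho:\Gamma\to(0,\frac12]$ be Borel, with $r\ge2\rho(x)$ for $\sigma$-a.e. $(x,r)$. Suppose that*
$$\int\frac1{|B(x,r)|}\int_{B(x,r)}|u(x)-u(y)|\,dy\,d\sigma(x,r)\le\kappa\|u\|\quad\text{for all }u\in C_c^\infty.\tag{4.1}$$
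*Then (1.2) holds with $\kappa'=C\kappa$.*

*Proof.* Let $\ell\le1$ and let $E$ be $\ell$-regular. Test (4.1) with a bump equal to $1$ on $B(y,\ell)$ and supported in $B(y,2\ell)$. This gives
$$\sigma(\{x\in B(y,\ell),\ r\ge4\ell\})\le C\kappa\ell^{n-1}.$$
Now let $x\in B(y,\ell)$, $r<4\ell$ and $\operatorname{dist}(x,\partial E)\le r/2$. Regularity gives $\operatorname{osc}(u,B(x,r))\ge c$ for $u=\chi_{E\cap B(y,5\ell)}$, and also $\|u\|\le C\ell^{n-1}$. Apply (4.1) to mollifications of $u$ and use Fatou's lemma. These pairs $(x,r)$ then also have measure at most $C\kappa\ell^{n-1}$, which proves (1.2) for $\ell\le1$.

For $\ell>1$, a maximal $\frac12$-separated subset of $\partial E\cap B(y,2\ell)$ has at most $C\ell^{n-1}$ points, by regularity and the relative isoperimetric inequality. The unit balls about these points cover the set in (1.2). ∎

For $x\in\Gamma_j$ put $B^\pm(x,t)=B(x\pm te_j,\frac35t)$. Given $s:\Gamma\to\{2^{-k}:k\ge1\}$, define
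$$Vu(x)=\operatorname{osc}\big(u,B(x,2s(x))\big)+\sum_{t=2^{-k}\le s(x)}\ \sum_\pm\operatorname{osc}\big(u,B^\pm(x,t)\big).$$

**Proposition 4.3.** *If (1.2) holds, there is a Borel function $s$ such that*
$$\int_\Gamma Vu\,d\mathcal H\le C\kappa'|Du|(\mathbb R^n)\quad\text{for all }u\in BV.$$

*Proof.* After subdividing, we may assume that $\rho\ge\rho_j>0$ on $\Gamma_j$. For a.e. $x\in\Gamma_j$, choose $s(x)\le\rho_j/4$ so small that
$$\mathcal H(\Gamma_j\cap B(x,t))\ge ct^{n-1}\quad\text{for }t\le2s(x).\tag{4.2}$$
The functional $\int_\Gamma Vu\,d\mathcal H$ is sublinear and lower semicontinuous in $L^1$. We use step functions, the coarea formula and a rescaled Lemma 4.1. It then suffices to prove $\int_\Gamma Va\,d\mathcal H\le C\kappa'\ell^{n-1}$ for $a=\chi_{Q\cap E}$, where $Q$ has side $\ell$ and $E$ is $\ell$-regular.

The measure $|Da|$ is supported on $Z=Q\cap(\partial E\cup\partial Q)$, and $|Da|(B(y,t))\le Ct^{n-1}$ for all balls. We regard the first term of $Va(x)$ as having scale $t=s(x)$.

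*Scales $t>\ell$.* Such a term is at most $C(\ell/t)^n$. It occurs only where $\rho(x)\ge t$ and $\operatorname{dist}(x,Q)\le2t$. By (1.2) for half-spaces, these points have measure at most $C\kappa't^{n-1}$. Summing over dyadic $t>\ell$ gives $C\kappa'\ell^{n-1}$.

*Scales $t\le\ell$.* These terms vanish unless $B_x=B(x,2\min\{s(x),\ell\})$ meets $Z$. Let $A_j$ be the set of such $x\in\Gamma_j$. If $y\in B^\pm(x,t)$, then $|x-y|<2t$ and $t/3\le\operatorname{dist}(y,\Sigma_j)\le2t$. By Poincaré's inequality and Fubini's theorem, the contribution of $\Gamma_j$ is therefore at most
$$\mathcal H(A_j)+C|Da|\Big(\bigcup_{x\in A_j}B_x\Big).$$
Apply the $5$-covering theorem to the balls $B_x$, and use the growth bound for $|Da|$ together with (4.2). The last expression is then at most
$$C\,\mathcal H\big(\{x\in\Gamma_j:\operatorname{dist}(x,Z)\le\min\{\rho_j,4\ell\}\}\big).$$
Sum over $j$ and apply (1.2) to $E$ and to $Q$. ∎

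*Proof of Theorem 1.2.* Proposition 4.2 with $\rho=r/2$ shows that (B) implies (1.2).

Conversely, assume (1.2) and let $u$ be smooth. Consecutive balls $B^+(x,2^{-k})$ overlap in a fixed proportion and shrink to $x$. Telescoping bounds the mean of $|u(x)-u(\cdot)|$ over $B(x,2s(x))$ by $CVu(x)$. So (1.1) holds with $r=2s$. ∎

## 5. Construction of the extension operator

Throughout this section we assume (A). The $BV$ counterpart of $J$ is
$$\tilde J=\{v\in BV:\ \mathcal H(S\cap\{|v|>t\}^{(1)})=0\text{ for all }t>0\}.$$
It contains $J$ and the characteristic functions of exterior sets. It also contains each $v\in BV$ such that $|v|\le g$ a.e. for some $g\in J$.

**Lemma 5.1.**

*(a) The union of two exterior sets is exterior, and $\tilde J$ is a linear space.*

*(b) $\tilde J$ contains the $L^1_{\rm loc}$-limits of its bounded sequences.*

*(c) If $v\in\tilde J\cap W^{1,1}_{\rm loc}(\mathbb R^n\setminus S)$ and $[v]=0$, then $v\in J$.*

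*Proof.* (a) If $E$ and $F$ are exterior, then $S\cap(E\cup F)^{(1)}$ lies in $\partial^*E\cup\partial^*F$ up to a null set. Its measure is finite, hence zero by (A). Now use $\{|v+w|>2t\}\subset\{|v|>t\}\cup\{|w|>t\}$ for a.e. $t$.

(b) Let $v_k\to v$, and let $E=\{|v|>t\}$ have finite perimeter. Choose $t_k\in(t/4,t/2)$ so that the sets $\{|v_k|>t_k\}$ have bounded perimeters. Then $F_k=E\setminus\{|v_k|>t_k\}$ has bounded perimeter, and $|F_k|\to0$. Moreover, $F_k$ has density at least $1/2$ at $\mathcal H$-a.e. point of $S\cap E^{(1)}$.

Lemma 2.1 thus covers almost all of $S\cap E^{(1)}$ by arbitrarily small balls with $\sum r_i^{n-1}$ bounded. Hence $\mathcal H(S\cap E^{(1)})$ is finite, and so zero by (A).

(c) The sets $\{\pm v>t\}$ are exterior for a.e. $t>0$. By the coarea formula and the definition of $\Gamma$, we have $|Dv|(S\setminus\Gamma)=0$. Since $[v]=0$, also $|Dv|(\Gamma)=0$. Thus $v\in W$. A Lebesgue point with $|v^*|>t$ lies in $\{|v|>t\}^{(1)}$, so $v|_S=0$. ∎

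**Proposition 5.2.** *There is a linear map $T:W^{1,1}|_S\to BV$ with $\|T\|\le C$ and $T(u|_S)-u\in\tilde J$ for all $u\in W$.*

*Proof.* Let $\mathcal F$ be a finite-dimensional space of traces. Call a linear map $T:\mathcal F\to BV$ *admissible* if $T(u|_S)-u\in\tilde J$ whenever $u|_S\in\mathcal F$. The admissible maps form a convex set.

Given $f_1,\dots,f_N\in\mathcal F$, choose $u_i\in W$ with $u_i|_S=f_i$ and $\|u_i\|\le2\|f_i\|$. Let $\mathcal R=\{a\in\mathbb R^N:\sum a_if_i=0\}$ and $X=\mathcal R^\perp$, and take $v$ from Proposition 3.2. The function $\operatorname{dist}(u,X)$ is bounded by a multiple of $\sum_a|a\cdot u|\in J$, where $a$ runs over a basis of $\mathcal R$. Therefore $v_i-u_i\in\tilde J$.

Since $v$ is $X$-valued, the $v_i$ satisfy every linear relation that the $f_i$ do. So $f_i\mapsto v_i$ extends to an admissible map with
$$\sum_i\|Tf_i\|\le C\sum_i\|f_i\|.\tag{5.1}$$

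Now let $f_1,\dots,f_N$ be a $\frac12$-net in the unit sphere of $\mathcal F$. Consider the convex set of $b\in\mathbb R^N$ for which some admissible $T$ has $\|Tf_i\|\le b_i$ for all $i$. Suppose it misses $(-\infty,2C)^N$, with $C$ from (5.1). Separation then gives a probability vector $\lambda$ with $\sum\lambda_i\|Tf_i\|\ge2C$ for all admissible $T$. This contradicts (5.1) for the vectors $\lambda_if_i$. So some admissible $T_{\mathcal F}$ has norm at most $4C$.

Let $Tf$ be the $L^1_{\rm loc}$-limit of $T_{\mathcal F}f$ along an ultrafilter refining the order filter on the subspaces $\mathcal F$. Closed balls of $BV$ are compact and metrizable in this topology. Lemma 5.1(b) completes the proof. ∎

Peetre's theorem prevents a linear choice of $z$ in Lemma 2.4 as a function of $f$. Under (B), we can still choose it linearly as a function of a $BV$ function having that jump.

**Proposition 5.3.** *If (B) holds, there is a linear map $R:BV\to\tilde J$ with $[Ru]=[u]$ and $\|R\|\le C\kappa$.*

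*Proof.* Take $s$ from Proposition 4.3. For each dyadic $t$, partition every set $\Gamma_j\cap\{s=2^{-k}\}$ with $2^{-k}\ge t$ into Borel pieces $A$ of diameter at most $t/20$. Choose $x_A\in A$, and for $x\in A$ put
$$K_tu(x)=u_{B(x_A+te_j,\,t/20)}-u_{B(x_A-te_j,\,t/20)}.$$
Then $K_tu\to[u]$ a.e. on $\Gamma$ as $t\to0$. The balls used in $K_tu(x)$ and $K_{t/2}u(x)$ lie in $B^\pm(x,t)$, so
$$|K_{s(x)}u(x)|+\sum_{t\le s(x)}|K_{t/2}u(x)-K_tu(x)|\le CVu(x).$$
Each term is constant on the pieces of a countable partition that does not depend on $u$. Hence there are Borel sets $A_i\subset\Gamma$ and linear functionals $\lambda_i$ with
$$[u]=\sum_i\lambda_i(u)\chi_{A_i},\qquad\sum_i|\lambda_i(u)|\,\mathcal H(A_i)\le C\kappa\|u\|.$$
Lemmas 2.4 and 5.1 give $z_i\in\tilde J$ with $[z_i]=\chi_{A_i}$ and $\|z_i\|\le C\mathcal H(A_i)$. Set $Ru=\sum\lambda_i(u)z_i$. ∎

*Proof of sufficiency in Theorem 1.1.* Define
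$$\operatorname{Ext}f=\mathcal S_S(Tf-RTf).$$
This map is linear, with norm at most $C(1+\kappa)$.

Let $u\in W$ have trace $f$. The terms of the series in (2.2) are compactly supported off $S$, so their sum lies in $\tilde J$. Therefore $\operatorname{Ext}f-u\in\tilde J$. This difference has no jump on $\Gamma$ and belongs to $W^{1,1}_{\rm loc}(\mathbb R^n\setminus S)$. By Lemma 5.1(c) it lies in $J$. Thus $\operatorname{Ext}f$ belongs to $W$ and has trace $f$. ∎

## 6. Necessity of the two conditions

Suppose that $\operatorname{Ext}$ exists, and put $\Pi u=\operatorname{Ext}(u|_S)$. Then $\Pi$ vanishes on $J$, and $\Pi u-u\in J$ for all $u\in W$.

### 6.1. Condition (A)

Assume, for a contradiction, that $Z=S\cap E^{(1)}$ has positive finite measure. For $\mathcal H$-a.e. $x\in Z$ we have $\limsup_{t\to0}t^{1-n}\mathcal H^{n-1}_\infty(Z\cap B(x,t))>0$ [Fe, 2.10.19]. Combine this with Lemma 2.2(a). We obtain a ball $B$ and a cover of $2B\setminus E^{(1)}$ by balls $B_i$, with $\sum r_i^{n-1}<\infty$, such that $Z\cap B\setminus\bigcup2B_i$ has positive measure.

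Let $\psi$ be the cutoff of the balls $B_i$. Let $\eta$ be a bump equal to $1$ on $B$ and supported in $2B$. Then $w=\eta(1-\psi)\in W$ vanishes on $S\setminus Z$, and $w^*=1$ on a compact set $K\subset Z$ of positive measure.

Covers of $Z$ by small balls give cutoffs $\psi_k$ with $\|\nabla\psi_k\|_1\le C\mathcal H(Z)$ and $\|\psi_k\|_1\to0$. For smooth $\phi$ we have $\Pi(\phi w)=\Pi(\phi w\psi_k)$. Letting $k\to\infty$,
$$\|\Pi(\phi w)\|\le\|\Pi\|\,\big(\|w\|+C\mathcal H(Z)\big)\sup_{2B}|\phi|.$$
So $\phi\mapsto\nabla\Pi(\phi w)$ extends to a bounded operator from $C(\overline{2B})$ to $L^1$. By Grothendieck's theorem, the gradients of the functions $v=\Pi(\phi w)$, $|\phi|\le1$, are uniformly integrable.

By Frostman's lemma, $K$ carries a nonzero measure $\nu$ with $\nu(B(x,t))\le t^{n-1}$. Let $v_\varepsilon$ be the mollification of $v$. Apply the Meyers–Ziemer inequality to $(1-\operatorname{dist}(\cdot,K)/\varepsilon)_+(v-v_\varepsilon)$. This gives
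$$\|\phi-v_\varepsilon\|_{L^1(\nu)}\le C\int_{\{\operatorname{dist}(\cdot,K)<2\varepsilon\}}|\nabla v|.$$
Since $|K|=0$, the right side tends to $0$ uniformly in $\phi$. For fixed $\varepsilon$, the functions $v_\varepsilon$ are uniformly bounded and uniformly Lipschitz. So the unit ball of $C(K)$ is precompact in $L^1(\nu)$. This is impossible, because $\nu$ has no atoms. Hence (A) holds. ∎

### 6.2. Condition (B)

For $x\in\Gamma_j$ and $N\ge0$, let $M_{j,N}v(x)$ be the mean of $v(x+te_j)$ over $2^{-N-1}\delta_j<t<2^{-N}\delta_j$. By Rellich's theorem, $M_{j,N}:W\to L^1(\Gamma_j)$ is compact. Integration along segments gives
$$\|v^*-M_{j,N}v\|_{L^1(\Gamma_j)}\le2\int_{U_j}|\nabla v|,\qquad\sum_N\|M_{j,N+1}v-M_{j,N}v\|_{L^1(\Gamma_j)}\le C\int_{U_j}|\nabla v|.\tag{6.1}$$
Put $L_{j,N}=M_{j,N}\Pi$ and
$$T_ju=(L_{j,N+1}u-L_{j,N}u)_{N\ge0}\in\ell^1(L^1(\Gamma_j)).$$
The operators $L_{j,N}$ are compact and vanish on $J$, and $L_{j,N}u\to u^*$ in $L^1(\Gamma_j)$. Since the tubes have bounded overlap,
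$$\sum_j\|T_ju\|\le C_0\|u\|,\qquad C_0=C\|\operatorname{Ext}\|.\tag{6.2}$$

We shall replace the terms of (6.2), one at a time, by the geometric quantities
$$\Delta_{j,r}u=\int_{\Gamma_j}\frac1{|B(x,r)|}\int_{B(x,r)}|u^*(x)-u(y)|\,dy\,d\mathcal H(x).$$
Precisely, we construct averages $\bar\Delta_j$ of finitely many $\Delta_{j,r}$, $r\le1$, such that for all $m\ge0$ and $u\in W$,
$$2^{-n}\sum_{j\le m}\bar\Delta_ju+\sum_{j>m}\|T_ju\|\le\|u\|_{(m)}:=(C_0+1-2^{-m})\|u\|+\sum_{j\le m}\int_{U_j}|\nabla u|.\tag{6.3}$$
The case $m=0$ is (6.2). Assume (6.3) for $m-1$. It says that
$$\|T_mu\|\le\Phi(u):=\|u\|_{(m-1)}-2^{-n}\sum_{j<m}\bar\Delta_ju-\sum_{j>m}\|T_ju\|.\tag{6.4}$$
From now on, limits in $k$ and $l$ are taken along a fixed free ultrafilter.

**Lemma 6.1.** *If $u_k$ is bounded in $W$ and $u_k\to u\in BV$ in $L^1_{\rm loc}$, then*
$$2^{-n}\lim_k\|u_k^*-u^-\|_{L^1(\Gamma_m)}\le\lim_k\Phi(u_k).$$

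*Proof.* We use an elementary property of $\ell^1$-sums of Banach spaces. Suppose $a_k$ is bounded and converges to $a$ in each component. Call $\alpha=\lim\|a_k-a\|$ its *escaping mass*. Then $\lim\|b+a_k-a\|=\|b\|+\alpha$ for every $b$, and therefore
$$\lim_k\lim_l\|a_k+a_l\|=2\lim_k\|a_k\|,\qquad\lim_k\lim_l\|a_k-a_l\|=2\alpha.\tag{6.5}$$
For a bounded Lipschitz function $\phi$, let $\alpha(\phi)$ be the escaping mass of $T_m(\phi u_k)$. The components converge by compactness, and $\alpha$ is a seminorm.

**Step 1: splicing.** Let $\phi$ be Lipschitz with $|\phi|\le1$. Assume that $\phi=1$ outside a compact set and on each $\Gamma_j$, $j<m$. Put
$$v_\pm=\tfrac{1\pm\phi}2\,u_k+\tfrac{1\mp\phi}2\,u_l.$$
Up to errors that vanish in the iterated limit, we have three facts.

- $\|v_+\|_{(m-1)}+\|v_-\|_{(m-1)}\le\|u_k\|_{(m-1)}+\|u_l\|_{(m-1)}$, because $(u_k-u_l)\nabla\phi\to0$ in $L^1$.
- For $j<m$, $\bar\Delta_jv_+=\bar\Delta_ju_k$ and $\bar\Delta_jv_-=\bar\Delta_ju_l$. Indeed, $v_+-u_k$ and $v_--u_l$ have zero trace on $\Gamma_j$ and tend to $0$ in $L^1_{\rm loc}$.
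- For $A=(T_j)_{j>m}$, we have $\|Av_+\|+\|Av_-\|\ge\|A(u_k+u_l)\|=\|Au_k\|+\|Au_l\|$, by (6.5).

Together with (6.4), these give
$$2\alpha(\phi)=\lim_k\lim_l\|T_m(v_+-v_-)\|\le\lim_k\lim_l\big(\Phi(v_+)+\Phi(v_-)\big)\le2\lim_k\Phi(u_k).$$

Fix a bump $0\le\eta\le1$ that equals $1$ near $\Gamma_m$ and vanishes on $\Gamma_j$ for $j<m$. For Lipschitz $\psi$ on $\Gamma_m$, let $\hat\psi$ be $\eta$ times the Whitney extension of $\psi$. It is Lipschitz and depends linearly on $\psi$. Moreover $|\hat\psi|\le\eta\|\psi\|_\infty$, and $|\nabla\hat\psi|\le C_\eta\|\psi\|_\infty/d_{\Gamma_m}$. Taking $\phi=1-\eta\pm\hat\psi$ above, we get
$$\alpha(\hat\psi)\le\lim_k\Phi(u_k)\quad\text{if }\|\psi\|_\infty\le1.\tag{6.6}$$

**Step 2: the part that does not escape is compact.** Write $L_N=L_{m,N}$. By Lemmas 2.4 and 2.2(b), there is a bounded sequence $z_k\in J$ converging in $L^1$ to some $z$ with $[z]=[u]$.

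We have $z^-=0$ on $\Gamma_m$. Indeed, if $F$ is exterior and $\chi_F^-(x)=1$ at $x\in\Gamma_m$, then $x$ is a density point of $F\cup E_m$. This union is exterior by Lemma 5.1(a), which applies because (A) is already proved.

So both traces of $u-z$ on $\Gamma_m$ equal $u^-$. It follows that $w=\mathcal S_{\Gamma_m}(u-z)$ lies in $W$, with $w^*=u^-$ on $\Gamma_m$. For $b_k=u_k-z_k-w$, estimate (2.3) gives
$$\lim_k\|\hat\psi b_k\|\le\|\psi\|_\infty\sup_k\|b_k\|+\int|\nabla\hat\psi|\,|u-z-w|\le C'\|\psi\|_\infty,$$
where $C'$ does not depend on $\psi$.

Hence $\Theta_N\psi=\lim_kL_N(\hat\psi b_k)$ extends to a compact operator $C(\Gamma_m)\to L^1(\Gamma_m)$. Also $(\Theta_{N+1}-\Theta_N)_N$ is bounded from $C(\Gamma_m)$ to the $L^1$-space $\ell^1(L^1(\Gamma_m))$. By Grothendieck's theorem, its tails are uniformly small. So $\Theta=\lim_N\Theta_N$ exists in operator norm and is compact.

Since $\hat\psi z_k\in J$, we have $\lim_N\lim_kL_N(\hat\psi u_k)=\Theta\psi+\psi u^-$. On the other hand,
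$$\psi u_k^*=L_0(\hat\psi u_k)+\sum_N(L_{N+1}-L_N)(\hat\psi u_k).$$
Subtract the termwise limit from this identity. With $f_k=u_k^*-u^-$, we find
$$\lim_k\|\psi f_k-\Theta\psi\|_{L^1(\Gamma_m)}\le\alpha(\hat\psi).\tag{6.7}$$

**Step 3: random signs.** Let $\{\theta_i\}$ be the piecewise multilinear partition of unity of mesh $\delta$, restricted to $\Gamma_m$. Then $\sum\theta_i^2\ge2^{-n}$. Take $\psi=\sum\varepsilon_i\theta_i$ with independent random signs. Since $|\psi|\le1$,
$$\mathbb E\|\psi f_k-\Theta\psi\|_1\ge\big\|\mathbb E\,\psi(\psi f_k-\Theta\psi)\big\|_1\ge2^{-n}\|f_k\|_1-\Big\|\sum_i\theta_i\,\Theta\theta_i\Big\|_1.$$
The last term is at most $\|\Theta\|$ for any operator $\Theta$. For a rank-one operator $\psi\mapsto\lambda(\psi)g$, it is at most $\|\lambda\|\max_i\|\theta_ig\|_1$, which tends to $0$ with $\delta$. Compact operators into $L^1$ are norm limits of finite-rank ones, so the term tends to $0$ for our $\Theta$. Now (6.6) and (6.7) prove the lemma. ∎

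Let $h$ be the height above $\Sigma_m$.

**Lemma 6.2.** *For each $r\in(0,1]$ there is $r'\in(0,r)$ such that, for all $u\in W$,*
$$2^{-n}\Delta_{m,r}u\le\Phi(u)+\int_{U_m}|\nabla u|+2^{-m-1}\|u\|+C_2\int_{\{r'<|h|<2r\}}|\nabla u|.$$

*Proof.* Otherwise the inequality fails for some $u_k$ with $\|u_k\|=1$ and $r_k'\to0$. We may assume that $u_k\to u\in BV$ in $L^1_{\rm loc}$. By (2.1) and lower semicontinuity of the variation,
$$\lim_k\Delta_{m,r}u_k\le\sum_\pm\lim_k\|u_k^*-u^\pm\|_{L^1(\Gamma_m)}+C_2\lim_k\int_{\{r_k'<|h|<2r\}}|\nabla u_k|.$$
The term with $u^-$ is at most $2^n\lim\Phi(u_k)$, by Lemma 6.1. The term with $u^+$ is at most $2\lim\int_{U_m}|\nabla u_k|$, by letting $k\to\infty$ and then $N\to\infty$ in (6.1). Comparing with the assumed failure gives $2^{-m-1}\le0$, a contradiction. ∎

*Proof of necessity in Theorem 1.1.* Choose $M\ge2^{m+1}C_2$ radii $r_1,\dots,r_M\le1$ with $2r_{i+1}<r_i'$. The corresponding strips in Lemma 6.2 are disjoint. So $\bar\Delta_m=\frac1M\sum_i\Delta_{m,r_i}$ satisfies
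$$2^{-n}\bar\Delta_mu\le\Phi(u)+\int_{U_m}|\nabla u|+2^{-m}\|u\|.$$
This is (6.3) for $m$, and the induction is complete.

Letting $m\to\infty$ gives $\sum_j\bar\Delta_ju\le C(1+\|\operatorname{Ext}\|)\|u\|$. This has the form (4.1), with $\rho$ on $\Gamma_j$ equal to half the least radius used in $\bar\Delta_j$. Proposition 4.2 and Theorem 1.2 give (B) with $\kappa\le C(1+\|\operatorname{Ext}\|)$. Together with Section 6.1, this finishes the proof. ∎

## 7. Results on special sets

*Proof of Corollary 1.3.* Since $\mathcal H|_\Gamma$ is locally finite, for a.e. $x\in\Gamma$ we can choose $\rho(x)\le1$ with $\mathcal H(\Gamma\cap B(x,t))\le Ct^{n-1}$ for $t\le10\rho(x)$. Discard the exceptional null set, and let $A$ be the set in (1.2).

If some $x\in A$ has $\rho(x)\ge\ell$, then $\mathcal H(A)\le\mathcal H(\Gamma\cap B(x,2\ell))\le C\ell^{n-1}$. Otherwise, apply the $5$-covering theorem to the balls $B(x,2\rho(x))$, $x\in A$. In each of them, both $E$ and its complement have density at least $c$. The relative isoperimetric inequality gives
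$$\mathcal H(A)\le C\sum_i\rho(x_i)^{n-1}\le CP(E,B(y,3\ell))\le C\ell^{n-1}.$$
So (B) holds with $\kappa\le C$.

Now let $S$ be $d$-thick with $d>n-1$. Suppose that $Z=S\cap E^{(1)}$ has positive finite $\mathcal H$-measure. By Lemma 2.2(a), some $x\in Z$ satisfies
$$\mathcal H^{n-1}_\infty\big((S\setminus Z)\cap B(x,t)\big)=o(t^{n-1}).\tag{7.1}$$
Since $\mathcal H^d_\infty(Z)=0$, this gives $\mathcal H^d_\infty(S\cap B(x,t))=o(t^d)$, a contradiction. ∎

**Lemma 7.1.** *Suppose (B) holds. Let $A\subset\mathbb R$ be such that $\mathcal H\big(\Gamma\cap([0,1]^{n-1}\times\{a\})\big)\ge\frac13$ for every $a\in A$. Then finitely many successive removals of isolated points exhaust $A$. In particular, $A$ is a finite union of discrete sets.*

*Proof.* Take $\rho$ from Theorem 1.2. For $a\in A$, choose $\delta(a)>0$ such that $\rho\ge\delta(a)$ on a subset of $\Gamma\cap([0,1]^{n-1}\times\{a\})$ of measure at least $\frac14$. Apply (1.2) to horizontal half-spaces. It shows that the intervals $I_a=(a-\delta(a),a+\delta(a))$ have overlap at most some integer $N$.

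Let $A_0=A$, and let $A_{k+1}$ be the set of non-isolated points of $A_k$. Suppose $a_N\in A_N$. Then we can choose distinct points $a_{k-1}\in A_{k-1}\cap I_{a_k}\cap\dots\cap I_{a_N}$ for $k=N,\dots,1$. The point $a_0$ lies in $N+1$ of the intervals, a contradiction. Hence $A_N=\emptyset$. ∎

*Proof of Corollary 1.4.* Let $S=\mathbb R^{n-1}\times K$. If $K$ has an isolated point, a small ball violates (A). If it has none, then every neighborhood of a point of $K$ meets $K$ in an uncountable set. All but countably many of the corresponding hyperplanes meet a given set $Z$ of finite measure in a null set. So (7.1) is impossible, and (A) holds.

Let $A$ be the set of endpoints. Cubes in the gaps are exterior sets. Together with Lemma 2.3(c), this gives $\Gamma=\mathbb R^{n-1}\times A$ up to a null set. If (B) holds, Lemma 7.1 applies.

Conversely, if $A$ is a finite union of discrete sets, there are $\delta(a)\in(0,1]$ for which the intervals $(a-2\delta(a),a+2\delta(a))$ have bounded overlap. Summing (2.1) over $a\in A$ gives (1.1). ∎

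*Proof of Corollary 1.5.* For the carpet, let $A$ be the set of left endpoints of the bounded gaps of the middle-thirds Cantor set. For $a\in A$, one third of the segment $[0,1]\times\{a\}$ consists of bottom sides of removed squares. These sides lie in $\Gamma$, up to a null set. Since $A$ has no isolated points, Lemma 7.1 shows that (B) fails.

For $n-1<d\le n$, let $K\subset[0,1]$ be an Ahlfors $(d-n+1)$-regular Cantor set. When $d=n$, such a set is obtained by removing the middle proportion $2^{-k}$ of each interval at stage $k$. Then $[0,1]^{n-1}\times K$ is Ahlfors $d$-regular. The endpoints of the gaps of $K$ form a set without isolated points, so (B) fails by Lemma 7.1.

For $d=n-1$, the set $[0,1]^{n-1}\times\{0\}$ violates (A). ∎
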